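# Non-smoothable $s$–cobordisms and fake Hopf surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1985 Cappell and Shaneson found non-product topological $s$–cobordisms from the quaternionic space forms $Y$ to themselves, and it has been open whether these can be smoothed. We show that most of them cannot. Moreover, identifying the two ends gives closed non-smoothable $4$–manifolds which are simple homotopy equivalent and stably homeomorphic to $S^1\times Y$. In particular there are free finite group actions on $S^1\times S^3$ which preserve no smooth structure.

## 0 Introduction

Let $m=2^r$, and let
$$\Gamma=\langle a,b\mid a^2=b^m,\ aba^{-1}=b^{-1}\rangle$$
be the generalized quaternion group of order $4m$, with central involution $z=a^2$. It has a representation $\nu:\Gamma\to SU(2)$ given by
$$a(x,y)=(-y,x),\qquad b(x,y)=(\zeta x,\zeta^{-1}y),\qquad \zeta=e^{\pi i/m}.$$
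The quotient $Y=S^3/\Gamma$ is a quaternionic space form, and $S^1\times Y$ is a Hopf surface.

In [CS1] Cappell and Shaneson used Freedman's theory to realize the elements of the Wall group $L_5^s(\mathbf Z\Gamma)$ by topological $s$–cobordisms from $Y$ to itself, and showed that some of them are not products. The topological classification was completed in [CS3] and [KS]. In [CS2] they also gave a smooth construction, which Akbulut studied in [A] for $r=1$. Whether the non-product examples can be smoothed was left open; this is Question (2) in the introduction of [C]. Unlike the non-orientable example of [MS], they have zero Kirby–Siebenmann invariant.

For an $s$–cobordism $W$ from $Y$ to itself, the *closure* of $W$ is the closed manifold $X$ obtained by identifying its two ends. A smoothing of $W$ gives a smoothing of $X$. A smoothing of $X$, however, need not contain any smooth copy of $Y$. We rule out these smoothings too.

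**Theorem 1** *For each $r\ge3$ there is a topological $s$–cobordism $W$ from $Y$ to itself whose closure $X$ admits no smooth structure. The manifold $X$ is simple homotopy equivalent to $S^1\times Y$, and $X\#(S^2\times S^2)$ is homeomorphic to $(S^1\times Y)\#(S^2\times S^2)$.*

As far as we know, all earlier closed non-smoothable $4$–manifolds with zero Kirby–Siebenmann invariant are detected by an intersection form, possibly that of a finite cover as in [FHMT]. Here every finite cover has $b_2=0$. One of these covers is homeomorphic to $S^1\times S^3$, which gives:

**Theorem 2** *For $r\geq3$ the group $\Gamma$ has a free orientation preserving action on the topological manifold $S^1\times S^3$ which is not smooth in any smooth structure.*

As $r$ grows, the same conclusion applies to almost all of the Cappell–Shaneson examples:

**Theorem 3** *For $r\ge 3$ there is an epimorphism $L_5^s(\mathbf Z\Gamma)\to\{\pm1\}^{r-2}$ such that, for every element outside its kernel, neither the corresponding $s$–cobordism nor its closure is smoothable.*

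The obstruction is a sign, which is the sign of the determinant of a group ring unit in a dihedral representation. Such signs were used by Rothaus [R] to obstruct $2$–dimensional realizations of Whitehead torsion (see also [KP]).

To relate this sign to smoothness, we study the charge one instantons on the universal cover of $X$, using Taubes' theory of periodic ends [T]. Furuta [F] and Buchdahl, Kwasik and Schultz [BKS] obtained invariant instantons from the fixed points of a group action. Our action is free, but a parity argument still produces a path of $\Gamma$–invariant solutions running from one end to the other. Donaldson's orientation theorem [D1], applied along this path, forces the sign to be positive. In effect we determine the sign of one flat connection in a count of the kind introduced by Furuta and Ohta [FO].

We do not know whether some non-product $s$–cobordism coming from the kernel in Theorem 3 is smoothable. Our argument gives no information for $r\le2$.

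## 1 The sign of an $s$–cobordism

Write $I=[0,1]$ and $S=S^2\times S^2$, and let $e,e'$ be the two factors of $S$. A *stable trivialization* of $W$ is a homeomorphism
$$f:W\# nS\to (Y\times I)\# nS$$
which is the identity on the boundary. It closes up to a homeomorphism $X\#nS\to(S^1\times Y)\#nS$, also denoted by $f$, which identifies $\pi_1(X)$ with $\mathbf Z\times\Gamma$.

Since $\pi_2(Y)=0$, the composite of $f$ with the collapse onto $Y\times I$ can be deformed to be constant on the summands $S$. This gives a simple homotopy equivalence $W\to Y\times I$ relative to the boundary, and hence a simple homotopy equivalence $X\to S^1\times Y$.

Let $\lambda$ be an even dimensional oriented orthogonal representation of $\Gamma$. If $Z$ is one of $W$, $Y\times I$, $X$, $S^1\times Y$, then $H_2(Z;\lambda)=0$, so
$$H_2(Z\#nS;\lambda)=H_2(nS)\otimes\lambda .$$
The maximal positive subspaces $H^+$ of this form make up a contractible space, so an orientation of one of them orients them all. The subspace $\bigoplus_i(e_i+e_i')\otimes\lambda$ defines the *standard orientation*. Equivalently, we project the Lagrangian $\bigoplus_i e_i\otimes\lambda$ isomorphically onto $H^+$.

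Put $\varepsilon_\lambda(f)=+1$ if $f$ preserves the standard orientations, and $\varepsilon_\lambda(f)=-1$ otherwise. This sign is the same before and after closing up. The main case is the adjoint representation $\mathfrak u(\nu)=\mathbf R\oplus\mathfrak{su}(\nu)$, for which we simply write $\varepsilon(f)$. Sections 3–6 prove:

**Proposition 4** *If the closure of $W$ is smoothable, then $\varepsilon(f)=+1$ for every stable trivialization $f$ of $W$.*

The first step is to make $f$ smooth.

**Lemma 5** *Suppose $X$ is smooth. After increasing $n$, there is a diffeomorphism $X\#nS\to(S^1\times Y)\#nS$ with the same sign as $f$, and with the same effect on orientations and fundamental groups.*

*Proof* We use two facts about the Casson–Sullivan invariant of a homeomorphism, which lies in $H^3(\,\cdot\,;\mathbf Z_2)$ and is additive under composition.

- If it vanishes, then after adding copies of $S$ the homeomorphism is pseudo-isotopic to a diffeomorphism ([FQ, §8.6], [G, §2]).
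- For any loop $\gamma$, the dual of $[\gamma]$ is the invariant of a self-homeomorphism $h$ supported in $(S^1\times B^3)\#S$, where $S^1\times B^3$ is a neighborhood of $\gamma$ [G, §3].

So it suffices to check that $\varepsilon(h)=+1$. The action of $h$ on $H_2(S)\otimes\lambda$ is obtained from a matrix over $\mathbf Z[t^{\pm1}]$ by substituting the holonomy of $\gamma$ for $t$. Every element of $SO(\lambda)$ gives an isometry in this way, so we may deform the holonomy to the identity. The action is then an isometry of $H_2(S)$ tensored with an even dimensional space, and its sign is $+1$. ∎

## 2 Construction of $W$

Let $r\geq 3$, and let a bar denote the involution $g\mapsto g^{-1}$ of a group ring. For $l$ prime to $6$ put
$$u_l(b)=\frac{b^l+1+b^{-l}}{b+1+b^{-1}}.$$
This is a symmetric Laurent polynomial, namely the Alexander polynomial of the $(3,l)$ torus knot. Since $u_l(1)=1$, we can write $u_l=1+h+\bar h$ with $h\in\mathbf Z[b^{\pm1}]$ and $h(1)=0$. Define
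$$x=1+h+ha\in\mathbf Z\Gamma .$$

The values of $u_l$ at the $m$–th roots of unity are cyclotomic units, so $u_l$ is a unit modulo $b^m-1$. In the group ring of the dihedral group $D=\Gamma/\langle z\rangle$ we have
$$x\,(1+\bar h-ha)=u_l .$$
Hence $x$ maps to a unit of $\mathbf ZD$.

The representation $\mathfrak u(\nu)$ factors through $D$. It is the sum of two lines on which $b$ acts trivially, and a plane on which $b$ rotates by $\omega=e^{2\pi i/m}$ and $a$ reflects. So the determinant of $x$ on $\mathfrak u(\nu)$ is
$$|1+h(\omega)|^2-|h(\omega)|^2=u_l(\omega).$$
Choose $l\equiv m/2+1 \pmod m$. Since $m\ge8$,
$$u_l(\omega)=\frac{1-2\cos(2\pi/m)}{1+2\cos(2\pi/m)}<0. \tag{1}$$

The module $\pi_2((Y\times I)\#S)$ is the hyperbolic plane over $\mathbf Z\Gamma$ with basis $e,e'$. Denote its Hermitian form by $\langle\ ,\ \rangle$.

**Lemma 6** *There are classes $v,w$ in this module with $\langle v,v\rangle=0$, $\langle v,w\rangle=1$, and $v\equiv xe$ modulo $1-z$.*

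*Proof* The ring $\Lambda=\mathbf Z\Gamma/(1+z)$ is an order in a quaternion algebra, with center $\mathcal O=\mathbf Z[\zeta+\bar\zeta]$. The bar induces quaternionic conjugation on it. For each odd prime $\mathfrak p$ of $\mathcal O$ we have $\Lambda/\mathfrak p\Lambda\cong M_2(\mathcal O/\mathfrak p)$.

The element $x$ has augmentation $1$, and $\Gamma$ is a $2$–group, so $x$ is a unit in the $2$–adic group ring. Therefore $x$ fails to be invertible in $\Lambda/\mathfrak p\Lambda$ only for a finite set $P$ of odd primes.

Let $K=\{y\in\Lambda: x\bar y+y\bar x=0\}$. This is the kernel of an $\mathcal O$–linear map $\Lambda\to\mathcal O$, so it is a direct summand of rank at least $3$. Every $3$–dimensional space of $2\times2$ matrices contains an invertible matrix, because the determinant is a nondegenerate quadratic form in four variables. By the Chinese remainder theorem, some $y\in K$ is invertible modulo every $\mathfrak p\in P$. Lift $y$ to $\mathbf Z\Gamma$ and put
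$$v=xe+(1-z)y\,e' .$$

Then $\langle v,v\rangle=(1-z)(x\bar y+y\bar x)=0$. The class $w$ exists if $x$ and $(1-z)y$ generate the unit right ideal, which we can check after completing at each rational prime. At $2$, the element $x$ is a unit. At an odd prime, the group ring is the product of the completions of $\mathbf ZD$ and $\Lambda$. In the first factor $x$ is a unit, and at each prime of the second factor either $x$ or $2y$ is a unit. ∎

The manifold $(Y\times I)\#S$ is spin, so $v$ and $w$ are represented by framed immersed spheres. In the oriented case $\langle v,v\rangle=0$ implies that the self-intersection number of $v$ vanishes. Finite groups are good, so the sphere embedding theorem ([FQ], [BKKPR, Chapter 20]) represents $v$ by a locally flat framed sphere with a geometric dual. Let $W$ be the result of surgery on this sphere.

The dual sphere shows that $\pi_1(W)=\Gamma$. Reversing the surgery gives a stable trivialization
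$$f:W\#S\to(Y\times I)\#S,\qquad f_*(e)=v .$$
The universal cover of $W$ is simply connected, has two boundary spheres and has Euler characteristic zero. Thus it is homeomorphic to $S^3\times I$ [FQ], and $W$ is an $h$–cobordism.

Up to sign, the torsion of $W$ is the torsion $\kappa$ of the isometry $f_*$, which satisfies $\kappa+\bar\kappa=0$. The group $\mathrm{Wh}(\Gamma)$ is torsion free and its involution is trivial [O, Chapters 7 and 14]. So $\kappa=0$, and $W$ is an $s$–cobordism.

Finally, with coefficients in $\mathfrak u(\nu)$ we have $v=xe$. Hence $f_*$ preserves the Lagrangian $e\otimes\mathfrak u(\nu)$ and acts on it by $x$. By (1),
$$\varepsilon(f)=-1. \tag{2}$$

## 3 Instantons on the universal cover

Until the end of the proof of Proposition 4, $W$ is any stably trivialized $s$–cobordism, and its closure $X$ has a smooth structure and a Riemannian metric.

Let $\widetilde X$ be the universal cover of $X$, and let $X_\infty=\widetilde X/\Gamma$, with covering translation $T$. Make the homotopy equivalence $X\to S^1\times Y$ smooth, and lift it to
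$$(\tau,p):X_\infty\to\mathbf R\times Y,\qquad \tau\circ T=\tau+1 .$$

Orient $\mathbf R\times S^3$ by the conformal map $(t,x)\mapsto e^{-t}x\in\mathbf C^2$, and orient $X$ accordingly. The basic anti-self-dual (ASD) instanton centered at $0\in \mathbf C^2$ descends to a connection $\mathbf I$ on $\mathbf R\times Y$. Its limit at $-\infty$ is the trivial connection $\theta$, and its limit at $+\infty$ is the flat connection $\nu$.

Since $\widetilde X$ is a periodic union of topological copies of $S^3\times I$, both of its ends are admissible in the sense of [T]. Fix a small $\delta>0$. Let $\mathcal B$ be the Hilbert manifold of gauge classes of irreducible charge one $SU(2)$ connections on $\widetilde X$ which are asymptotically trivial, in $L^2_3$ with weight $e^{\delta|\tau|}$. Gauge transformations may have arbitrary limits at the two ends. The group $\mathbf Z\times\Gamma$ acts on $\mathcal B$, and $F^+$ is an equivariant Fredholm section. Call its zero set $\mathcal M$.

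We also use the operator
$$D_A=(d_A+\delta\,d\tau)^*\oplus(d_A+\delta\, d\tau)^+:\ \Omega^1(\mathrm{ad})\to\Omega^0(\mathrm{ad})\oplus\Omega^+(\mathrm{ad})$$
on unweighted Sobolev spaces. It describes the deformations of $A$ together with a framing at $-\infty$. So when $A$ is irreducible with limit $\theta$ at $-\infty$, the linearization of $F^+$ has index $\operatorname{ind}D_A-3$ and has the same orientation line as $D_A$. Since $d\tau$ is periodic, the formula for $D_A$ also makes sense on $X$ and on its cyclic covers $X_k=X_\infty/T^k$.

We need the following results of [T, §§3–10]. They are written there for one end, and their proofs apply to each end separately. The versions with flat coefficients follow by passing to the finite cover.

**(A)** If $A$ is flat on the ends, then $D_A$ is Fredholm. Suppose $Z$ has two admissible ends, with $\tau\to-\infty$ on one and $\tau\to+\infty$ on the other, and $A$ is a flat connection trivialized by a two-ended finite cover with $b_1=0$. Then $\operatorname{ind}D_A=-b^+(Z;\mathrm{ad}\,A)$. On $X_\infty$ the operators $D_\theta$ and $D_\nu$ are invertible. By Fourier transform they are then invertible on every $X_k$, with a bound independent of $k$.

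**(B)** An ASD connection with small energy on each of a run of consecutive periods has curvature decaying exponentially with the distance from the ends of the run. A finite energy ASD connection on $\widetilde X$ is exponentially asymptotic to the trivial connection, and its energy lies in $8\pi^2\mathbf Z$.

**(C)** Since $b^+(\widetilde X)=0$, the concentrated charge one instantons are regular. Center and scale identify them with a collar $\widetilde X\times(0,\epsilon)\subset\mathcal M$.

The collar is equivariant, so $\Gamma$ acts freely on it. Define
$$c:\mathcal B\to\mathbf R,\qquad c(A)=\frac1{8\pi^2}\int_{\widetilde X}\tau\ \mathrm{tr}(F_A\wedge F_A).$$
This function is smooth and $\Gamma$–invariant, and translation by $T$ adds $1$ to it. Let $\mathcal M_0$ be $\mathcal M$ with $\widetilde X\times(0,\epsilon/2)$ removed.

**Lemma 7** *The quotient $\mathcal M_0/T$ is compact. Equivalently, $c$ is proper on $\mathcal M_0$.*

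*Proof* By (B), every element of $\mathcal M$ has a definite amount of energy in some period. Given a sequence in $\mathcal M_0$, translate its terms so that this is a fixed period, and take an Uhlenbeck limit. The limit has positive energy, counting bubbles. By (B) this energy is a multiple of $8\pi^2$, so it is all of the energy.

A bubble would put the sequence into the deleted part of the collar. So the limit is a charge one instanton, and it is irreducible because $H^2(\widetilde X)=0$. No energy escapes along the ends, so (B) gives convergence in the weighted norm. ∎

## 4 Checking that the index is correct

Fix a chain of subgroups, each of index two in the next,
$$\langle z\rangle\subset\langle a\rangle\subset\Gamma_1\subset\dots\subset\Gamma_r=\Gamma,\qquad \Gamma_i=\langle a,b^{m/2^i}\rangle .$$
For $H$ in this chain, let $\mathcal B_H$ be the space of gauge classes of $SU(2)$ connections on $\widetilde X/H$, with limits $\theta$ and $\nu|_H$, which pull back to elements of $\mathcal B$. It is connected, since a bundle with given flat ends is determined by its charge. Pull-back identifies $\mathcal B_H$ with a component of the fixed set $\mathcal B^H$.

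**Lemma 8** *Every $H$–fixed point of $\mathcal M$ lies in $\mathcal B_H$.*

*Proof* Let $[A]$ be fixed. Since $A$ is irreducible and $H$ has trivial Schur multiplier, $H$ acts on the bundle by unitary maps preserving $A$. This action is unique up to a character of $H$. At the two ends it gives $2$–dimensional representations $\gamma_-$ and $\gamma_+$. The determinant bundle has a parallel section, so $\det\gamma_-=\det\gamma_+$.

Transfer the bundle to $\mathbf R\times S^3$ by the equivariant proper homotopy equivalence, and extend it over the poles of $S^4$. Its equivariant second Chern class is $c_2(\gamma_-)$ plus a multiple of the Thom class of $\nu$. Comparing with $\mathbf I$, which has the same charge, we get
$$c_2(\gamma_+)-c_2(\gamma_-)=c_2(\nu). \tag{3}$$
Here $c_2(\nu)$ generates $H^4(H;\mathbf Z)\cong\mathbf Z/|H|$.

Restrict (3) to $\langle z\rangle$. This shows that $z$ acts as $-1$ in exactly one of $\gamma_\pm$, which we call $\gamma$. By the equality of determinants, $z$ acts as $+1$ in the other, which we call $\gamma'$.

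If $H=\langle z\rangle$, we twist by a character to make $\gamma_-=\theta$, and we are done.

Let $H=\langle a\rangle$. If $\gamma(a)$ is scalar, then $\gamma'(a)$ has eigenvalues $1,-1$, and twisting by a character of order $4$ exchanges the roles of $\gamma$ and $\gamma'$. So we may assume that $\gamma=\nu$. Then $\gamma'(a)=\pm1$, and a further twist makes $\gamma'=\theta$. As $c_2(\nu)$ has order $4$, (3) forces $\gamma=\gamma_+$.

Finally let $H$ be a quaternion group, of order $4q$. Then $\gamma$ is the representation $\nu_j$ obtained from $\nu$ by replacing $\zeta$ with $\zeta^j$, for some odd $j$. Hence $\gamma'$ maps the dihedral group $H/\langle z\rangle$ into $SU(2)$. That group is generated by involutions, so its image is central, and a twist makes $\gamma'=\theta$.

The equivariant map $(x,y)\mapsto(x^j,y^j)$ shows that $c_2(\nu_j)=j^2c_2(\nu)$. So (3) reads $\pm j^2\equiv1 \pmod{4q}$, according as $\gamma=\gamma_\pm$. Reducing modulo $4$ shows that the sign is $+$. As $q$ is a power of $2$, it follows that $j\equiv\pm1\pmod{2q}$, that is, $\gamma_+=\nu$. ∎

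**Lemma 9** *The section $F^+$ has index $5$ on $\mathcal B$, and index $1$ on each $\mathcal B_H$.*

*Proof* On the standard cylinder the basic instanton is regular. Its deformations are one dilation and the four translations of $\mathbf C^2$, and $z$ negates the translations. So the statement holds for the standard cylinder, and we only need to show that $X$ gives the same indices. We do this on $X_\infty$; the argument for its finite covers is identical.

By Lemma 5 there is a smooth copy of $Y$ in $X\#nS$. A lift of it to the infinite cyclic cover meets only finitely many of the summands $S$. So for some $N$ it lies in $Z=X_\infty\#NS$, and splits $Z$ into a left part $Z_-$ and a right part $Z_+$. Their $\Gamma$–covers have $H_1=0$, by Mayer–Vietoris.

Put the connection $\theta$ on $Z_-$, the instanton $\mathbf I$ on a long neck around $Y$, and $\nu$ on $Z_+$. We compute the index on $Z$ in two ways, using excision ([DK, §7.1], [D2, §3.3]) and (A):
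$$\operatorname{ind}(X_\infty)-3N=-3b^+(Z_-)+\operatorname{ind}(\mathbf R\times Y)-b^+(Z_+;\mathfrak{su}(\nu)).$$

Topologically, $Z_+$ is a compact cobordism from $Y$ to $Y$ followed by copies of $W$. The ends of this compact cobordism can be identified compatibly with the $\Gamma$–covering, without changing the twisted intersection forms. On a closed topological manifold, twisting by a representation of a finite group multiplies both the Euler characteristic and the signature by the rank [W, §§13B, 14B]. Hence $b^+(Z_+;\mathfrak{su}(\nu))=3b^+(Z_+)$. Since $b^+(Z_-)+b^+(Z_+)=N$, the two indices agree. ∎

## 5 Finding an invariant instanton

Add a constant to $\tau$ so that $0$ is a regular value of $c$ on the boundary $\widetilde X\times\{\epsilon/2\}$ of $\mathcal M_0$. For $H$ in our chain, the section $(F^+,c)$ has index zero on $\mathcal B_H$. Its zero set is compact, by Lemma 7 and because no fixed point lies in the collar. So it has a well defined number of zeros $n(H)\in\mathbf Z_2$. All perturbations below are small, and are made in a neighborhood of a compact zero set.

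**Proposition 10** $n(\Gamma)=1$.

*Proof* We begin with a remark on a Fredholm section which is equivariant under an involution. Suppose that it has index zero along the fixed set, and non-negative index in the normal directions. Then it can be made transverse equivariantly, in three steps. First make the fixed zeros nondegenerate within the fixed set. Next, near each of these finitely many points, add a term linear in the normal coordinates to make the normal derivative onto. Finally perturb away from the fixed set, where the action is free.

Apply this to the involution $z$ and the section $(F^+,c)$ on $\mathcal B$. By Lemmas 8 and 9 the fixed index is $0$ and the normal index is $4$. No perturbation is needed near the boundary of $\mathcal M_0$. We obtain a compact $4$–manifold with an involution, whose fixed points are isolated and number $n(\langle z\rangle)$ modulo $2$. Its boundary is a level set $M$ of $c$ in $\widetilde X\times\{\epsilon/2\}$.

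Remove small balls around the fixed points and divide by $z$. This gives a bordism over $B\mathbf Z_2$ from $M/z$ to one copy of $\mathbf{RP}^3$ for each fixed point. Now $M/z$ separates the two ends of $\widetilde X/z\simeq\mathbf{RP}^3$, so it represents the generator of $H_3(\widetilde X/z;\mathbf Z_2)$. Evaluating the generator of $H^3(B\mathbf Z_2;\mathbf Z_2)$ on the two ends of the bordism gives $n(\langle z\rangle)=1$.

Next let $H'\subset H$ be consecutive groups in the chain. The group $H/H'$ acts as an involution on $\mathcal B^{H'}$. By Lemma 8 the zeros of $(F^+,c)$ there lie in $\mathcal B_{H'}$, and the fixed zeros lie in $\mathcal B_H$. By Lemma 9 the fixed index and the normal index are both $0$. After an equivariant perturbation the non-fixed zeros come in pairs, so $n(H)=n(H')$. ∎

The determinant line of $D_A$ is orientable over $\mathcal B_\Gamma$. Indeed, up to the constant $-1$, every gauge transformation can be deformed to have compact support. Excision then reduces the question to a closed manifold, where it is Donaldson's theorem ([D1], [DK, §5.4]). Since $\mathcal B_\Gamma$ is connected, $T$ either preserves or reverses this orientation.

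**Corollary 11** *The translation $T$ preserves the orientation.*

*Proof* Perturb $F^+$ on $\mathcal B_\Gamma/T$ so that its zero set is a closed $1$–manifold, cut out transversely. The map $c$ from this $1$–manifold to $\mathbf R/\mathbf Z$ has mod $2$ degree $n(\Gamma)=1$. So some component has odd degree $k$.

This component lifts to a line in $\mathcal B_\Gamma$ on which $T^k$ acts as a translation. Along the line, the determinant line is the tangent line. So $T^k$ preserves the orientation, and as $k$ is odd, so does $T$. ∎

## 6 Sliding the instanton through one period

Let $B_s$, $0\le s\le1$, be a path of connections on $Y$ from $\theta$ to $\nu$, in the homotopy class traced out by $\mathbf I$. On the closed manifold $X_k$ the operators $D_{p^*B_s}$ are invertible at $s=0$ and $s=1$. So their determinant lines have canonical orientations at both endpoints. Put $\sigma(X_k)=+1$ if these orientations agree under transport along the path, and $\sigma(X_k)=-1$ otherwise.

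For odd $k$, the operator on $X_k$ is the sum of the operator on $X$ and some complex linear operators. Hence $\sigma(X_k)=\sigma(X)$.

Moving an instanton through one period changes the connection on that period from $\nu$ to $\theta$. The next proof makes this precise by the usual rotation trick for excision.

**Proposition 12** $\sigma(X)=+1$.

*Proof* Let $\psi:\mathbf R\to[0,1]$ be a smooth function equal to $0$ near $-\infty$ and $1$ near $+\infty$. Pulling back the connection $B_{\psi(t)}$ on $\mathbf R\times Y$ by $(\tau,p)$ gives a connection $A(\psi)$ on $X_\infty$. An orientation over $\mathcal B_\Gamma$ orients the determinant lines of all the $A(\psi)$ continuously.

Fix such a function $\chi$ which is locally constant outside $[-1,1]$. Let $k$ be large and odd, and put
$$\psi_s(t)=s\chi(t+2k)+(1-s)\chi(t-2k),$$
$$\psi'_s(t)=s\chi(t+2k)+(1-s)\chi(t-3k).$$
Consider the operator $D_{A(\psi_s)}\oplus D_{p^*B_s}$ on $X_\infty\sqcup X_k$. Over the region $0<\tau<k/2$ the two manifolds and the two operators are identical, so there we may regard a section as a pair of sections on one manifold.

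For $0\le\phi\le\pi/2$, conjugate the operator on this region by a rotation of the pair, whose angle increases with $\tau$ from $0$ to $\phi$ at a rate $O(1/k)$. This adds a zeroth order term of size $O(1/k)$, supported inside the region. We get a family of Fredholm operators over a square, with coordinates $(s,\phi)$.

At $\phi=\pi/2$ the operator is isomorphic to the one obtained by cutting $X_\infty$ and $X_k$ along a cross-section and regluing them crosswise. The resulting manifold is $X_\infty$ with $k$ extra periods. Identify it with $X_\infty$ by the identity on the left. The operator is then $D_{A(\psi'_s)}$.

Now look at the sides $s=0$ and $s=1$ of the square. On these, $D_{A(\psi_s)}$ is a translate of the fixed operator $D_{A(\chi)}$, whose kernel and cokernel are concentrated near the step of $\chi$. By (A), the inverse of $D_{p^*B_s}$ is bounded independently of $k$. The perturbation is $O(1/k)$, and it lies far from the step.

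So for large $k$, transport in the $\phi$ direction is given by the canonical orientation on $X_k$ together with the identification of the neighborhoods of the steps in $A(\psi_s)$ and $A(\psi_s')$. This identification is the identity for $s=1$, and it is $T^k$ for $s=0$.

The determinant line over the square is trivial. Going around its boundary, we find that $\sigma(X_k)$ is the sign by which $T^k$ acts on the orientation over $\mathcal B_\Gamma$. This sign is $+1$ by Corollary 11. ∎

*Proof of Proposition 4* By Lemma 5 we may assume that $f:X\#nS\to(S^1\times Y)\#nS$ is a diffeomorphism. Let $Z$ be either of these two manifolds, and use the ordinary operators $d_A^*\oplus d_A^+$ on $Z$.

The connections $\theta$ and $\nu$ both lie on the trivial bundle. At $\nu$ the kernel is zero and the cokernel is $H^+(Z;\mathfrak{su}(\nu))$. At $\theta$ the kernel is three copies of $H^1(Z;\mathbf R)$, and the cokernel is three copies of $H^0(Z;\mathbf R)\oplus H^+(Z;\mathbf R)$. The lines $H^0$ and $H^1$ are oriented by $1$ and $[d\tau]$.

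Therefore transport from $\theta$ to $\nu$ matches the orientations of $H^+(Z;\mathbf R)$ with those of $H^+(Z;\mathfrak{su}(\nu))$. In other words, it defines an orientation $o(Z)$ of $H^+(Z;\mathfrak u(\nu))$. By Donaldson's theorem $o(Z)$ does not depend on the path or on the metric. Hence $f$ preserves these orientations.

It remains to compare $o(Z)$ with the standard orientation. When $n=0$, $o(X)$ is just a sign. Turning on $\delta$ at $\theta$ maps $[d\tau]$ to a positive multiple of $1\in H^0$, to first order. So $o(X)$ equals $\sigma(X)$ up to a universal sign. Proposition 12 applies to $S^1\times Y$ as well as to $X$, and therefore $o(X)=o(S^1\times Y)$.

For general $n$, use a path of connections which are trivial on the summands $S$. The connected sum formula ([DK, §§7.1–7.2]) adds the constant space $H^+(nS)\otimes\mathfrak{su}(2)$ to the cokernel along the whole path. At the flat endpoints it agrees with the splitting of cohomology. So $o(Z)$ differs from the standard orientation by a sign which depends only on $n$, and is the same for both choices of $Z$. It follows that $f$ preserves the standard orientations, that is, $\varepsilon(f)=+1$. ∎

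**Corollary 13** (Theorems 1 and 2) *The closure $X$ of the $s$–cobordism of Section 2 is not smoothable, and it is a quotient of $S^1\times S^3$ by a free action of $\Gamma$.*

*Proof* The first assertion follows from (2) and Proposition 4. The other properties of $X$ in Theorem 1 were established in Sections 1 and 2.

The $\Gamma$–cover of $X$ is obtained from $S^3\times I$ by identifying its ends, and it is orientable. So it is homeomorphic to $S^1\times S^3$. A $\Gamma$–invariant smooth structure on it would descend to $X$. ∎

## 7 More on the sign

We get further obstructions by applying Proposition 4 to the covers of $W$.

*Proof of Theorem 3* For $3\le i\le r$, let $\lambda_i$ be the representation of $\Gamma$ induced from the representation $\mathfrak u(\nu)$ of $\Gamma_i$. It is even dimensional and orientable.

An element of $L_5^s(\mathbf Z\Gamma)$ is represented by a simple isometry $\varphi$ of a hyperbolic form. Let $\varepsilon_i(\varphi)$ be the sign by which $\varphi$ acts on the orientation of $H^+$ with coefficients in $\lambda_i$. This sign is multiplicative. It is $+1$ on the interchange of $e$ and $e'$, and on every isometry which restricts to a simple automorphism of the standard Lagrangian. So by the definition of $L_5^s$ [W, §6] we get a homomorphism
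$$(\varepsilon_3,\dots,\varepsilon_r):L_5^s(\mathbf Z\Gamma)\to\{\pm1\}^{r-2}.$$

The $s$–cobordism corresponding to $\varphi$ is obtained from $(Y\times I)\#nS$ by surgery on spheres representing $\varphi(e_1),\dots,\varphi(e_n)$. So it has a stable trivialization $f$ with $\varepsilon_{\lambda_i}(f)=\varepsilon_i(\varphi)$. This is also the sign $\varepsilon$ of the lift of $f$ to the cover with fundamental group $\Gamma_i$. If the closure is smoothable, then so are its covers, and Proposition 4 gives $\varepsilon_i(\varphi)=+1$ for all $i$.

To see that the homomorphism is onto, carry out the construction of Section 2 with an arbitrary $l$ prime to $6$. Put $d=m/2^i$. The complexification of $\lambda_i$ is the sum of the representations induced from the characters $b\mapsto\xi$ of $\langle b\rangle$, where $\xi^d=1$ or $\xi^d=\omega^d$. On such a summand the determinant of $x$ is $u_l(\xi)$. Since $u_l(\xi)u_l(-\xi)=u_l(\xi^2)$, the determinant of $x$ on $\lambda_i$ is
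$$u_l(1)\,u_l(\omega^d)=u_l(\omega^d),$$
where $\omega^d$ is the root of unity with argument $2\pi/2^i$.

Given $j$ with $3\le j\le r$, choose $l\equiv2^{j-1}+1\pmod m$. The determinant is then $1$ for $i<j$, and it is negative for $i=j$, as in (1). The resulting $r-2$ sign vectors form a triangular system, so they generate $\{\pm1\}^{r-2}$. ∎

**Remark 14** Proposition 10 climbs from $\langle z\rangle$ to $\Gamma$ in steps of index two, so it depends on $\Gamma$ being a $2$–group. We do not know whether Proposition 4 holds when $Y$ is the Poincaré sphere.

## References

[A] S Akbulut, *Cappell–Shaneson's 4–dimensional $s$–cobordism*, Geom. Topol. 6 (2002) 425–494

[BKKPR] S Behrens, B Kalmár, M H Kim, M Powell, A Ray (editors), *The disc embedding theorem*, Oxford Univ. Press (2021)

[BKS] N Buchdahl, S Kwasik, R Schultz, *One fixed point actions on low-dimensional spheres*, Invent. Math. 102 (1990) 633–662

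[CS1] S Cappell, J Shaneson, *On 4–dimensional $s$–cobordisms*, J. Differential Geom. 22 (1985) 97–115

[CS2] S Cappell, J Shaneson, *Smooth nontrivial 4–dimensional $s$–cobordisms*, Bull. Amer. Math. Soc. 17 (1987) 141–143

[CS3] S Cappell, J Shaneson, *On four-dimensional $s$–cobordisms II*, Comment. Math. Helv. 64 (1989) 338–347

[C] W Chen, *Smooth $s$–cobordisms of elliptic 3–manifolds*, J. Differential Geom. 73 (2006) 413–490

[D1] S Donaldson, *The orientation of Yang–Mills moduli spaces and 4–manifold topology*, J. Differential Geom. 26 (1987) 397–428

[D2] S Donaldson, *Floer homology groups in Yang–Mills theory*, Cambridge Univ. Press (2002)

[DK] S Donaldson, P Kronheimer, *The geometry of four-manifolds*, Oxford Univ. Press (1990)

[FQ] M Freedman, F Quinn, *Topology of 4–manifolds*, Princeton Univ. Press (1990)

[FHMT] S Friedl, I Hambleton, P Melvin, P Teichner, *Non-smoothable four-manifolds with infinite cyclic fundamental group*, Int. Math. Res. Not. (2007)

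[F] M Furuta, *A remark on a fixed point of finite group action on $S^4$*, Topology 28 (1989) 35–38

[FO] M Furuta, H Ohta, *Differentiable structures on punctured 4–manifolds*, Topology Appl. 51 (1993) 291–301

[G] D Galvin, *The Casson–Sullivan invariant for homeomorphisms of 4–manifolds*, arXiv:2405.07928

[KP] A Kupers, M Powell, *Some remarks on $h$–cobordisms between smooth 4–manifolds*, arXiv:2604.27635

[KS] S Kwasik, R Schultz, *Vanishing of Whitehead torsion in dimension four*, Topology 31 (1992) 735–756

[MS] T Matumoto, L Siebenmann, *The topological $s$–cobordism theorem fails in dimension 4 or 5*, Math. Proc. Cambridge Philos. Soc. 84 (1978) 85–87

[O] R Oliver, *Whitehead groups of finite groups*, Cambridge Univ. Press (1988)

[R] O Rothaus, *On the non-triviality of some group extensions given by generators and relations*, Ann. of Math. 106 (1977) 599–612

[T] C Taubes, *Gauge theory on asymptotically periodic 4–manifolds*, J. Differential Geom. 25 (1987) 363–430

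[W] C T C Wall, *Surgery on compact manifolds*, second edition, Amer. Math. Soc. (1999)
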